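# Pointwise Local Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local equilibrium is the principle that a conservative particle system, observed near a given site at a given late time, resembles one of its equilibrium states. For nongradient systems such as the lattice gas with site disorder, the available proofs establish it only after averaging over space and time. We remove both averages for a class of exclusion processes that includes this model, in every dimension and every bounded environment. From any initial configuration, the state at time $t$ is squeezed with high probability between two equilibrium samples of nearly equal density, throughout any prescribed box of radius $\delta\sqrt t$. The error is polynomial in $\delta$ if the initial law lies between two nondegenerate equilibria. The proof treats the law of the process as locally exchangeable and runs De Giorgi's regularity argument on its predictive distributions. As an application, hydrodynamic limits for these models hold site by site.

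## 1. Introduction

Let $\eta=(\eta_x)_{x\in\mathbb Z^d}$ be a random configuration of particles and holes. If swapping two sites never changes its law, then de Finetti's theorem provides a random density given which the $\eta_x$ are i.i.d. These laws are the equilibria of the simplest conservative dynamics. The hypothesis of *local equilibrium* says that a system started far from equilibrium acquires the same structure near any given site, with a density that varies slowly in space. It is the basis of the hydrodynamic description of particle systems (De Masi et al., 1984; Spohn, 1991; Kipnis and Landim, 1999).

However, what is usually proved is weaker. The entropy method of Guo, Papanicolaou and Varadhan (1988) gives local equilibrium at a site and time chosen at random. It says nothing about a prescribed site at a prescribed time. This matters most in a disordered medium, where each site has its own equilibrium density and the average mixes them together.

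One way to remove the averaging is duality, which needs closed equations for the correlations. Another is to compare the process with its own translates, which needs translation invariance. The lattice gas with site disorder has neither property. Its hydrodynamic limit is due to Faggionato and Martinelli (2003) and Quastel (2006), but to our knowledge pointwise local equilibrium has remained open.

We settle this problem, with no assumption on the initial state and no statistical assumption on the environment. Our starting point is the *local exchangeability* of Campbell, Syed, Yang, Jordan and Broderick (2019). They showed that when swaps of nearby observations are cheap, the directing measures inherit their smoothness from the cost of the swaps, and predictive distributions are close to local empirical measures. Their theorems do not apply directly, because the dynamics controls only a sum of squared swap costs. We prove versions suited to that control. The chain rule expresses relative entropy through predictive distributions, so these versions let us treat the predictive distributions much like the solution of a parabolic equation.

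Sections 2.1 and 2.2 give the model and the main theorem. Section 2.3 relates swap costs, predictive distributions and empirical averages, and Section 2.4 states the regularity estimates behind the theorem. Section 3 contains applications, and Section 4 describes what remains open. All proofs are in the appendices.

### 1.1. Related work

Pointwise local equilibrium is classical for symmetric exclusion, by duality (De Masi et al., 1984). Landim (1993) derived it from the hydrodynamic limit for translation-invariant attractive systems with product initial laws. In one dimension it is known for exclusion with nonzero drift (Bahadoran and Mountford, 2006) and for asymmetric zero-range processes with site disorder (Bahadoran et al., 2020). Couplings that dominate symmetric exclusion at the price of a small increase in density appear in Baldasso and Teixeira (2018). For the nongradient models considered here, the hydrodynamic theorems concern spatial averages (Xu, 1993; Komoriya, 1998; Faggionato and Martinelli, 2003; Quastel, 2006). The same is true of the quantitative nongradient limit of Funaki, Gu and Wang (2024).

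Three further ideas are borrowed. The localized entropy inequality follows Fritz (1990). Proposition 6(a) is a form of the moving particle lemma in Quastel (2006). The pattern of truncation, local boundedness and shrinking of level sets is that of De Giorgi (1957), in the parabolic form of Ladyzhenskaya, Solonnikov and Ural'tseva (1968). We prove each of these in the form needed.

## 2. Local equilibrium

### 2.1. Definition

Let $\mathbb T$ be the $d$-dimensional discrete torus of side $L$, or $\mathbb Z^d$ with $L=\infty$. Write $|x|$ for the sup-distance to the origin and $\Lambda_n=\{x:|x|\le n\}$. The exclusion process with rates $p(x,y)$ has generator
$$\mathcal Lf(\eta)=\sum_{x,y}p(x,y)\,\eta_x(1-\eta_y)\,[f(\eta^{xy})-f(\eta)],$$
where $\eta^{xy}$ is $\eta$ with sites $x$ and $y$ swapped. Started from $m$, its law at time $t$ is $mP_t$.

**Definition 1.** Let $r\ge2$ be an integer. The rates are *$r$-regular* if
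$$p(x,y)=\frac1{\pi_x}\sum_{\mathsf c\in\mathcal C}a_{\mathsf c}\,\mathbf 1[(x,y)\text{ is an edge of }\mathsf c],$$
where $\pi_x,a_{\mathsf c}\in[1/r,r]$ and $\mathcal C$ is a family of directed cycles such that:

1. each cycle consists of between $2$ and $r$ distinct sites and has diameter at most $r$, and each site lies on at most $r$ cycles;
2. $\pi$ is constant on every cycle with three or more sites;
3. any two nearest neighbours are joined by a path of at most $r$ cycle edges, ignoring orientation.

Condition 2 reflects the fact that a stationary product measure must satisfy detailed balance between sites of different density (Bramson and Liggett, 2005, Theorem 1).

**Example 2.** In the *lattice gas with site disorder*, $p(x,y)=a_{xy}/\pi_x$ for nearest neighbours, where $a_{xy}=a_{yx}$ and $\pi_x$ are bounded above and below. These rates are regular, with one two-site cycle for each bond.

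For a *level* $s\in[0,1]$, let $\nu_s$ be the product measure with densities
$$\rho_x(s)=\frac{\pi_xs^2}{\pi_xs^2+(1-s)^2}.$$
Put $\nu_s=\nu_0$ for $s<0$ and $\nu_s=\nu_1$ for $s>1$. Each $\nu_s$ is stationary. We write $m\preceq m'$ if there is a coupling $\eta\le\zeta$ with $\eta\sim m$ and $\zeta\sim m'$. The process is Feller, and $P_t$ preserves this order (Liggett, 1985, Chapter VIII).

**Definition 3.** A law $m$ is in *$\varepsilon$-equilibrium* on $\Lambda$ if some probability space carries $\eta\sim m$, a random level $G\in[0,1]$, and configurations $\xi^\pm$ with conditional laws $\nu_{G\pm\varepsilon}$ given $G$, such that
$$\mathbb P\left(\xi^-_x\le\eta_x\le\xi_x^+\text{ for all }x\in\Lambda\right)\ge1-\varepsilon .$$

### 2.2. de Finetti representation

The main result gives such a representation in every box of diffusive size.

**Theorem 4.** *For every $\varepsilon\in(0,1/2)$ there is $\delta=\delta(d,r,\varepsilon)>0$ with the following property. For all $r$-regular rates, initial laws $m$, sites $x$, times $t$ and integers $1\le R\le\delta\min(\sqrt t,L)$, the law $mP_t$ is in $\varepsilon$-equilibrium on $x+\Lambda_R$.*

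*If $\nu_{\kappa_0}\preceq m\preceq\nu_{1-\kappa_0}$ for some $\kappa_0>0$, one can take $\delta=\varepsilon^C$ with $C=C(d,r,\kappa_0)$.*

The scale $\sqrt t$ cannot be improved, as symmetric exclusion started from a step shows. On small sets the theorem gives approximate conditional independence.

**Corollary 5.** *If $m$ is in $\varepsilon$-equilibrium on $\Lambda$, then for every finite $A\subset\Lambda$,*
$$\mathbb E\,d_{\rm TV}\big(\mathbb P(\eta_A\in\cdot\mid G),\ \nu_G|_A\big)\le C(r)\,\varepsilon|A|.$$

### 2.3. Local empirical levels

Fix a law $m$ and a finite set $A$. For distinct $x,y\in A$, define the *swap cost* by
$$\sigma_A(x,y)^2=\sum_{\xi\in\{0,1\}^{A\setminus\{x,y\}}}\left(\sqrt{m(\xi,1,0)/\pi_x}-\sqrt{m(\xi,0,1)/\pi_y}\right)^2,$$
where the last two arguments are $\eta_x$ and $\eta_y$. Put $\sigma_A(x,x)=0$. The cost vanishes for mixtures of the $\nu_s$, and it increases with $A$ by the triangle inequality in $\ell^2$. When $\pi\equiv1$, the swap changes the law of $\eta_A$ by at most $\sqrt2\,\sigma_A(x,y)$ in total variation. Thus $\sigma_A$ plays the part of the premetric of local exchangeability.

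The *empirical level* of a finite set $B$ is
$$\hat s_B=\frac{\sqrt{U_B}}{\sqrt{U_B}+\sqrt{V_B}},\qquad U_B=\frac1{|B|}\sum_{y\in B}\frac{\eta_y}{\pi_y},\qquad V_B=\frac1{|B|}\sum_{y\in B}(1-\eta_y).$$
It is an increasing function of $\eta$. The *predictive level* of $x$ given $\eta_S$ is the random $s$ with $\rho_x(s)=\mathbb P(\eta_x=1\mid\eta_S)$.

**Proposition 6.** *The following hold with $C=C(r)$.*

*(a) For any $x_0,\dots,x_j\in A$, we have $\sigma_A(x_0,x_j)\le C\sum_i\sigma_A(x_{i-1},x_i)$.*

*(b) Let $B,B'\subset A$ have $n$ sites each, and let $\bar\sigma$ be the largest cost of a swap between them. Then $\mathbb E(\hat s_B-\hat s_{B'})^2\le C(\bar\sigma^2+n^{-1/2})$.*

*Now let $S$, $\{x\}$ and $B'$ be disjoint subsets of $A$ with $|B'|=n$, and let $s$ be the predictive level of $x$ given $\eta_S$.*

*(c) Let $B\subset S$ have $n$ sites, and let $\bar\sigma$ be the largest swap cost within $B\cup B'\cup\{x\}$. Then $\mathbb E(s-\hat s_B)^2\le C(\bar\sigma+n^{-1/4})$.*

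*(d) If $U_{B'}\le\nu_k(U_{B'})$ and $V_{B'}\ge\nu_k(V_{B'})$ almost surely, where $k\in[0,1]$, then*
$$\mathbb E(s-k)_+^2\le \frac Cn\sum_{y\in B'}\sigma_A(x,y)^2 .$$

Part (d) has no sampling error. This is what allows us to reach individual sites. Empirical levels also identify the level $G$ in Theorem 4.

**Corollary 7.** *If $m$ is in $\varepsilon$-equilibrium on $\Lambda$, then $\mathbb E|\hat s_B-G|\le C(r)(\varepsilon+|B|^{-1/2})$ for every finite nonempty $B\subset\Lambda$.*

### 2.4. Regularity

Fix an integer $R\ge1$ and $\kappa\in(0,1/4)$, and put $\beta=1/(20d)$. From now on, positive constants $c$, $C$ and $M_0$ depend only on $d,r,\kappa$. At scale $M\ge M_0$ we use the weights
$$w_n=(1-e^{-1/M})e^{-(n-R)/M}\quad(n\ge R),\qquad W_x=e^{-(|x|-R)_+/M}.$$

Enumerate the sites in order of nondecreasing $|x|$, and let $s_x$ be the predictive level of $x$ given all earlier sites. For $0<k<1$, let $H_n$ be the relative entropy of $m$ with respect to $\nu_k$ on $\Lambda_n$. Let $\Phi_x(s|k)$ be the relative entropy of $\mathrm{Ber}(\rho_x(s))$ with respect to $\mathrm{Ber}(\rho_x(k))$. The chain rule gives
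$$\Psi_{k,M}(m):=\sum_{n\ge R}w_nH_n=\sum_xW_x\,\mathbb E\,\Phi_x(s_x|k).\tag{1}$$

The *energy* of $m$ is
$$\mathcal E_M(m)=\sum_{n\ge R}w_nD_n,\qquad D_n=\sum_{\{x,y\}\subset\Lambda_n}\sigma_{\Lambda_n}(x,y)^2,$$
where the last sum is over nearest neighbours. The *truncated entropies* are
$$J^+_{k,M}(m)=\min_{m'\succeq m}\Psi_{k,M}(m'),\qquad J^-_{k,M}(m)=\min_{m'\preceq m}\Psi_{k,M}(m').$$
We set $J^+_{k,M}=0$ for $k\ge1$ and $J^-_{k,M}=0$ for $k\le0$. They correspond to the integrals of $(u-k)_\pm^2$ in De Giorgi's method.

Exchanging particles and holes turns $r$-regular rates into $r^3$-regular rates, with $\pi_x$ replaced by $1/\pi_x$ and $s$ by $1-s$. It changes swap costs by bounded factors. Every statement about $J^+$ therefore has a mirror image for $J^-$.

Call a law *saturated at $k$* if $s_x\ge k$ almost surely for all $x$. By Lemma 14, $J^+_{k,M}(m)$ has a minimizer that is saturated at $k$. We call such a minimizer a *representative* of $m$ for $J^+_{k,M}$. Representatives for $J^-$ are defined symmetrically, and the representative for $\Psi_{1/2,M}$ is $m$ itself.

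The first estimate says that the dynamics makes representatives locally exchangeable.

**Proposition 8.** *Let $F=\sum_ia_iF_i$ be a finite sum with $a_i>0$. Suppose each $F_i$ is $\Psi_{1/2,M}$, or $J^+_{k,M}$ with $\kappa\le k<1$, or $J^-_{k,M}$ with $0<k\le1-\kappa$. Then $F(mP_t)\le e^{Ct/M^2}F(m)$. Moreover, every interval $I\subset[0,M^2]$ contains a time $t$ at which representatives $m_t^i$ of $mP_t$ satisfy*
$$\sum_ia_i\,\mathcal E_M(m^i_t)\le CF(m)/|I| .$$

The second turns a small truncated entropy per site into domination at every site.

**Proposition 9.** *There are constants $\lambda\in(0,1/16]$ and $C_1\ge1$ with the following property. Let $\max(R,M_0)\le M\le L/8$, $k\ge\kappa$, $M^{-\beta}\le\varepsilon\le1$, $0<\delta\le1$ and $t\in[M^2/4,M^2]$. Suppose $J^+_{k,M}(m)\le\delta\varepsilon^2M^d$, and put $q=C_1(\delta+M^{-\beta})$.*

*(a) If $n\ge1$ and $\lambda^n\ge M^{-1/8}$, there is a law $\tilde m$ with*
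$$d_{\rm TV}(mP_t,\tilde m)\le q,\qquad J^+_{k+\varepsilon,\lambda^nM}(\tilde m)\le\lambda^{10dn}\varepsilon^2M^d+1 .$$

*(b) There is a coupling of $\eta\sim mP_t$ and $\xi\sim\nu_{k+\varepsilon}$ in which $\eta\le\xi$ on $\Lambda_R$ with probability at least $1-q$.*

Say that $m$ is *$\theta$-trapped by $(k,\omega)$ at scale $M$* if $J^+_{k+\omega,M}(m)$ and $J^-_{k-\omega,M}(m)$ are both at most $\theta\omega^2M^d$. The third estimate moves one side of a trap inward with positive probability.

**Proposition 10.** *There is a constant $p_0>0$, and for every $\delta\in(0,1]$ there are $\gamma\in(0,\kappa/4)$ and $\theta_0>0$, with the following property. Let $k\in[\kappa,1-\kappa]$, $0<\omega\le1$, $R\le M\le\theta_0L$ and $M^{-\beta}\le\theta_0\omega^2$. If $m$ is $\theta_0$-trapped by $(k,\omega)$ at scale $M$, then $mP_{M^2/4}\ge p_0m_1$ as measures, for a law $m_1$ with*
$$\min\left\{J^+_{k+(1-4\gamma)\omega,M}(m_1),\ J^-_{k-(1-4\gamma)\omega,M}(m_1)\right\}\le\delta\gamma^2\omega^2M^d .$$

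## 3. Examples

### 3.1. Pointwise hydrodynamics with site disorder

Consider $r$-regular rates on tori of side $L\to\infty$, with arbitrary initial laws. Suppose there is a function $\bar\rho$ such that, for each level $s$ and each cube $Q\subset(\mathbb R/\mathbb Z)^d$, the average of $\rho_x(s)$ over $x/L\in Q$ tends to $\bar\rho(s)$. This holds almost surely in Example 2 when the $\pi_x$ are i.i.d. By Lemma 13, $\bar\rho$ is a homeomorphism of $[0,1]$.

**Corollary 11.** *Fix $t>0$. Suppose there is a deterministic function $u$ such that, for every cube $Q$, the average of $\eta_{tL^2}(x)$ over $x/L\in Q$ converges in probability to the average of $u$ over $Q$. Then $u$ has a continuous version, and for every finite $A\subset\mathbb Z^d$,*
$$\max_x\ d_{\rm TV}\Big(\mathrm{Law}\big(\eta_{tL^2}|_{x+A}\big),\ \nu_{\bar\rho^{-1}(u(x/L))}\big|_{x+A}\Big)\to0 .$$

The hypothesis is the hydrodynamic limit at the single time $t$. Thus, whenever the theorems of Faggionato and Martinelli (2003) or Quastel (2006) give a deterministic limit, local equilibrium holds at every site for almost every environment. This includes sites whose surroundings are atypical.

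No homogenization is needed for the following description of long-time behaviour.

**Corollary 12.** *In Example 2 on $\mathbb Z^d$, for every environment and every initial law $m$, each weak limit point of $mP_t$ as $t\to\infty$ is a mixture of the $\nu_s$.*

### 3.2. Asymmetric jumps

Let $p(x,y)=p(y-x)$ have finite range and mean zero, with support generating $\mathbb Z^d$. These rates are regular with $\pi\equiv1$, by the cycle decomposition of Xu (1993). Indeed, the nonnegative mean-zero weights on the support form a rational cone, so $p$ is a positive combination of integer weights. Each integer weight lists the steps of a closed walk. Split the walk into cycles and take all translates.

Corollary 11 therefore applies to the hydrodynamic limits of Xu (1993) and Komoriya (1998) for these rates, including from deterministic initial configurations. Theorem 4 also allows the cycle weights to vary arbitrarily in space within fixed bounds.

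## 4. Discussion

Entropy production gives only an averaged form of local exchangeability. We have shown that, together with monotonicity, this forces a de Finetti representation around every site at every late time.

The result has limitations. Our constants deteriorate near the empty and full states, so for general initial laws we obtain uniform convergence but no polynomial rate. We do not show that $G$ concentrates for a deterministic initial state, except through a hydrodynamic limit. The proof also requires bounded disorder and an order-preserving dynamics. Extending Theorem 4 to Kawasaki dynamics with interaction would need a substitute for the truncated entropy.

## Appendix A: Proofs

The logical order is Lemmas 13 and 14, Proposition 6, Lemma 15, Proposition 8, Lemmas 16 and 17, Propositions 9 and 10, and then Theorem 4. We write
$$\Phi^+_x(s|k)=\Phi_x(s\vee k|k),\qquad \langle f\rangle=M^{-d}\sum_xW_xf_x,$$
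and drop the subscript $M$ when it is fixed. If $R\le M\le L/8$, then $c\le\langle1\rangle\le C$. For $s\in[0,1]$ we also have
$$\nu_s(U_B)=s^2c_B,\qquad\nu_s(V_B)=(1-s)^2c_B,\tag{2}$$
where $c_B$, the average of $(\pi_ys^2+(1-s)^2)^{-1}$ over $B$, lies in $[c,C]$.

### Proof of Theorem 4

The class of regular rates is translation invariant, so take $x=0$.

*Step 1: one change of scale.* Take $\gamma,\theta_0$ from Proposition 10 with $\delta=1/(4C_1)$. Put
$$\gamma'=p_0\gamma/16,\qquad\lambda_*=\lambda^n,\qquad\theta=\lambda_*^{2d},\qquad q=2C_1\theta/\gamma'^2 .$$
Here $n$ is a large constant. In particular we require $\theta\le\min(\theta_0,\kappa/(2C_1))$ and $q\le p_0/16$. Below, "trapped" means $\theta$-trapped.

Let $m$ be trapped by $(k,\omega)$ at scale $M$, where $k\in[\kappa,1-\kappa]$ and $\omega\le1$. Assume
$$\max\{R,(C_2/\omega)^{2/\beta}\}\le M\le L/C_2,\tag{3}$$
where $C_2$ is a large constant chosen after $n$. Write $\mu=mP_{M^2/2}$.

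Proposition 9(a) and its mirror image, with gap $\gamma'\omega$, give laws $m^\pm$ within distance $q$ of $\mu$ such that
$$J^\pm_{k\pm(1+\gamma')\omega,\lambda_*M}(m^\pm)\le h:=\lambda_*^{10d}\omega^2M^d+1 .$$
Suppose the bound in Proposition 10 holds for $J^+$; the other case is symmetric. Apply Proposition 9(a) to $m_1$, with gap $\gamma\omega$ and time $M^2/4$. This gives a law $m^*$ within distance $1/2$ of $m_1P_{M^2/4}$ such that $J^+_{k+(1-3\gamma)\omega,\lambda_*M}(m^*)\le h$.

The common part $\mu\wedge m^+\wedge m^-$ has mass at least $1-2q$. Its common part with $m^*$ has mass at least $p_0/2-2q\ge p_0/4$. We can therefore write
$$\mu=\tfrac{p_0}4\,\mu_1+\left(1-\tfrac{p_0}4-2q\right)\mu_2+2q\,\mu_3,$$
where the $\mu_i$ are laws, the first term is at most each of $m^*,m^+,m^-$, and the second is at most each of $m^+,m^-$.

For large $n$ and $C_2$ we have $4(h+1)/p_0\le\theta(\omega/2)^2(\lambda_*M)^d$. By Lemma 14(b,c), at scale $\lambda_*M$:

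- $\mu_1$ is trapped by $(k-2\gamma\omega,(1-\gamma)\omega)$;
- $\mu_2$ is trapped by $(k,(1+\gamma')\omega)$;
- $\mu_3$ is trapped by $(k,C\omega(q\lambda_*^d)^{-1/2})$.

For the last claim, Proposition 8 and Lemma 14 give $J^\pm_{k\pm\omega,\lambda_*M}(\mu_3)\le C\theta\omega^2M^d/q$, with $C$ independent of $n$. A width above $1$ can be replaced by $1$, since $(k,1)$ traps every law. For large $n$, the mean of the new width is at most
$$\left(1+\gamma'-p_0\gamma/4+C\lambda_*^{d/2}/\gamma'\right)\omega\le(1-2\gamma')\omega .\tag{4}$$

*Step 2: iteration.* Put $\omega_*=\varepsilon^2/(32C_1)$, and choose $j_*\le C\log(1/\varepsilon)$ with $(1-2\gamma')^{j_*}\le\varepsilon\omega_*/4$. Define
$$M^{(j)}=\lambda_*^{\,j-j_*}R\,(C_2/\omega_*)^{2/\beta},\qquad t_j=t-\frac{(M^{(j)})^2}{2(1-\lambda_*^2)} .$$
Then $t_{j+1}-t_j=(M^{(j)})^2/2$ and $t-t_j\in[(M^{(j)})^2/2,(M^{(j)})^2]$. If $R\le\varepsilon^C\min(\sqrt t,L)$ with $C$ large, then $t_0\ge0$, and (3) holds at every scale $M^{(j)}$ with $0\le j\le j_*$ whenever $\omega\ge\omega_*$.

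The law $mP_{t_0}$ is trapped by $(1/2,1/2)$. Treat a component at time $t_j$, trapped by $(k,\omega)$ at scale $M^{(j)}$, by the following rules in order.

1. If $k\notin[\kappa,1-\kappa]$ and $\omega<\kappa$, make a *boundary stop*.
2. If $k\notin[\kappa,1-\kappa]$ and $\omega\ge\kappa$, move $k$ to the nearest endpoint of that interval. The law remains trapped, since one condition weakens and the other is vacuous.
3. If $\omega\le\omega_*$, make a *regular stop*. Otherwise, if $j<j_*$, split by Step 1.

By (4) and Markov's inequality, the components that never stop have total weight at most $\varepsilon/4$. Evolving all terminal components to time $t$ writes $mP_t$ as a finite mixture. It remains to construct $G$ and $\xi^\pm$ on each component.

At a regular stop, set $G=k$. Apply Proposition 9(b) and its mirror image with gap $\varepsilon/2$ and $\delta=4\omega_*^2/\varepsilon^2$, and glue the two couplings along $\eta$. Since $\omega\le\varepsilon/2$, the inequalities of Definition 3 fail with probability at most $\varepsilon/4$.

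At a boundary stop with $k<\kappa$, we have $J^+_{2\kappa,M}\le\theta\kappa^2M^d$. Proposition 9(b) bounds the configuration on $\Lambda_R$ by a sample of $\nu_{3\kappa}$, except with probability $2C_1\theta\le\kappa$. Set $G=0$. The case $k>1-\kappa$ is symmetric. On unstopped components, choose $G$ and the couplings arbitrarily. Taking $\kappa=\varepsilon/4$ proves the first assertion.

*Step 3: the rate.* Take $\kappa=\kappa_0/4$, so that the constants do not depend on $\varepsilon$. Replace $R$ by $R\lceil C/\varepsilon\rceil$. Let $E$ be the event that $\Lambda_R$ contains at most $\sum_{x\in\Lambda_R}\rho_x(7\kappa/2)$ particles at time $t$.

Given a boundary stop with $k<\kappa$, Chebyshev's inequality for $\nu_{3\kappa}$ shows that $E$ has probability at least $1/4$. On the other hand, $mP_t\succeq\nu_{4\kappa}$ gives $mP_t(E)\le CR^{-d}$. Together with the mirror argument, boundary stops have total weight at most $CR^{-d}\le\varepsilon/4$. Counting them as failures proves the second assertion. ∎

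### Proof of Corollary 5

For $x\in A$,
$$\mathbb P(\xi^-_x<\xi^+_x)=\mathbb E(\xi_x^+-\xi_x^-)+\mathbb P(\xi_x^->\xi_x^+)\le C\varepsilon .$$
Hence $\mathbb P(\eta_A\ne\xi_A^+)\le C\varepsilon|A|$. The measures $\nu_{G+\varepsilon}$ and $\nu_G$ differ on $A$ by at most $C\varepsilon|A|$. ∎

### Proof of Proposition 6

(a) Erase loops so that the sites are distinct. Let $\pi^\eta=\prod_x\pi_x^{\eta_x}$ and $F(\eta)=\sqrt{m(\eta)/\pi^\eta}$ for $\eta\in\{0,1\}^A$. Then
$$\sigma_A(x,y)^2=\sum_\xi\pi^\xi\,\big(F(\xi,1,0)-F(\xi,0,1)\big)^2 .$$
Keep $F$ fixed and raise the weights $\pi_{x_0},\pi_{x_j}$ to $r$ in this formula. Each cost changes by a factor in $[1,r^2]$.

Consider three distinct sites $x,y,z$. Let $f_u$ be $F$ with the only particle among these sites at $u$, and let $g_u$ be $F$ with the only hole at $u$. In the weighted $\ell^2$ norm over the remaining coordinates,
$$\sigma_A(x,z)^2=\|f_x-f_z\|^2+\pi_y\|g_x-g_z\|^2,$$
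and likewise for the other two pairs. Hence $\sigma_A(x,z)\le\sigma_A(x,y)+\sigma_A(y,z)$ whenever $\pi_y\le\min(\pi_x,\pi_z)$.

Split the path at an interior site of largest weight. In both halves the endpoints are again at least as heavy as the interior sites, so induction proves (a).

(b) Put $j_{yz}=\eta_y(1-\eta_z)/\pi_y$. For any function $g$ of $\eta_A$,
$$|\mathbb E\,g\,(j_{yz}-j_{zy})|\le\sigma_A(y,z)\sqrt{2\,\mathbb E\,g^2(j_{yz}+j_{zy})}+C\sup_\eta|g(\eta^{yz})-g(\eta)| .\tag{5}$$
To see this, replace $g(\xi,1,0)$ and $g(\xi,0,1)$ by whichever is smaller in absolute value, at the price of the last term. Then factor $m(\xi,1,0)/\pi_y-m(\xi,0,1)/\pi_z$ as a difference of squares and use Cauchy–Schwarz.

The averages of $j_{yz}$ and $j_{zy}$ over $y\in B$, $z\in B'$ are $X=U_BV_{B'}$ and $Y=U_{B'}V_B$. Take $g=(X-Y)/(X+Y+n^{-1/2})$. A swap changes $g$ by at most $Cn^{-1/2}$. Averaging (5) shows that $Z=\mathbb E\,g(X-Y)$ satisfies
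$$Z\le\bar\sigma\sqrt{2Z}+Cn^{-1/2},$$
and so $Z\le C(\bar\sigma^2+n^{-1/2})$. Since $\sqrt{U}+\sqrt{V}\ge c$ for both sets,
$$(\hat s_B-\hat s_{B'})^2\le C(\sqrt X-\sqrt Y)^2\le C\big(2g(X-Y)+n^{-1/2}\big).$$
Taking expectations proves (b).

(c) The average of $j_{xy}-j_{yx}$ over $y\in B'$ equals $(U_{B'}+V_{B'}/\pi_x)(\eta_x-\rho_x(\hat s_{B'}))$. Apply (5) with
$$g=\frac{\operatorname{sign}(s-\hat s_B)}{U_{B'}+V_{B'}/\pi_x}.$$
The numerator depends only on $\eta_S$, so these swaps change $g$ by at most $C/n$. Therefore
$$\mathbb E|\rho_x(s)-\rho_x(\hat s_B)|=\mathbb E\big[\operatorname{sign}(s-\hat s_B)(\eta_x-\rho_x(\hat s_B))\big]\le C\big(\bar\sigma+1/n+\mathbb E|\hat s_B-\hat s_{B'}|\big).$$
Now use (b) and Lemma 13(a).

(d) Apply the reverse triangle inequality in $\ell^2$ separately for each value of $\eta_S$. This gives
$$\mathbb E\left(\sqrt{\mathbb E[\eta_xV_{B'}/\pi_x\mid\eta_S]}-\sqrt{\mathbb E[(1-\eta_x)U_{B'}\mid\eta_S]}\right)^2\le\frac1n\sum_{y\in B'}\sigma_A(x,y)^2 .$$
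By the hypothesis and (2), the expression inside the square is at least
$$\sqrt{\frac{c_{B'}}{\pi_xs^2+(1-s)^2}}\ \big(s(1-k)-(1-s)k\big).$$
When $s\ge k$, this is at least $c(s-k)$. ∎

### Proof of Corollary 7

Under $\nu_s$ with $0<s<1$,
$$\mathbb E\left(\sqrt{U_B}-\sqrt{\nu_s(U_B)}\right)^2\le\operatorname{Var}(U_B)/\nu_s(U_B)\le C/|B|,$$
and similarly for $V_B$. By (2), $\nu_s(|\hat s_B-s|)\le C|B|^{-1/2}$, which is also true for $s\in\{0,1\}$. With probability at least $1-\varepsilon$, the value $\hat s_B(\eta)$ lies between $\hat s_B(\xi^-)$ and $\hat s_B(\xi^+)$. ∎

### Proof of Proposition 8

The function $\varphi(t)=F(mP_t)$ is lower semicontinuous by Lemma 14(b). Since the dynamics preserves order, $m_t^iP_u$ is a competitor in the minimum defining $F_i(mP_{t+u})$. Lemma 15 therefore bounds the upper right derivative:
$$D^+\varphi(t)\le-c\sum_ia_i\mathcal E(m_t^i)+CM^{-2}\varphi(t).$$

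A lower semicontinuous function $f$ with $D^+f\le0$ everywhere is nonincreasing. Indeed, for $\epsilon>0$ the set $\{t\in[a,b]:f(t)\le f(a)+\epsilon(t-a)\}$ is closed, and its maximum must be $b$. Applying this to $e^{-Ct/M^2}\varphi(t)$ gives the first claim.

Let $E$ be the infimum of $\sum_ia_i\mathcal E(m^i_t)$ over $I$. Applying the same fact on $I$ to $e^{-Ct/M^2}\varphi(t)+ce^{-C}Et$ gives $E|I|\le CF(m)$. If $F(m)>0$, doubling $C$ yields a suitable time. If $F(m)=0$, the differential inequality shows that all the energies vanish. ∎

### Proof of Proposition 9

We may assume $k+\varepsilon<1$. Let $\lambda=\lambda_0$ be the constant of Lemma 17. Apply that lemma repeatedly, using scale $\lambda^iM$ and gap $\varepsilon_i=2^{-i-1}\varepsilon$ at step $i\ge0$. Give each step $i\ge1$ the duration $(\lambda^iM)^2$. Give step $0$ the rest of the time $t$, which lies in $[\lambda^2M^2,M^2]$.

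While $\lambda^i\ge M^{-1/8}$, we have $2^{-i}\ge M^{-1/32}$ and hence $\varepsilon_i\ge M^{-1/10}$. Thus
$$\varepsilon_i^4(\lambda^iM)^{2d}\ge M^{7d/4-2/5},\tag{6}$$
and the hypotheses of the lemma hold for $M\ge M_0$.

After $i$ steps, the truncated entropy is at most $h_i=\lambda^{10di}\delta\varepsilon^2M^d+1$. The semigroup contracts total variation, so the accumulated error is at most
$$C\sum_{i<n}\frac{h_i+1}{\varepsilon_i^2(\lambda^iM)^d}\le C\delta+CM^{-1/2}.$$
The gaps sum to less than $\varepsilon$, which proves (a).

For (b), take the largest allowed $n$. Then $h_n\le2$. Add one more step, with ratio $M^{-1/(100d^2)}$ in place of $\lambda$. By (6) the lemma applies, and this step costs at most $CM^{-1/2}$ in total variation. It leaves truncated entropy at most $3M^{-1/(10d)}$, at some level $k'\le k+\varepsilon$.

Since $H_R\le\Psi$, Pinsker's inequality puts the dominating minimizer within $CM^{-\beta}$ of $\nu_{k'}$ on $\Lambda_R$. Gluing the couplings proves (b). ∎

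### Proof of Proposition 10

We choose a large $K$, then a large integer $N$, and finally a small $\theta_0$. Constants written $C_K$ may depend on $K$. Note that $M\ge\theta_0^{-1/\beta}$, so laws with energy at most $CM^{d-2}$ are slow in the sense of Lemma 16.

Put $b=\min(k+\omega,1)$, so that $\kappa\omega\le b-k\le\omega$. In uses of Proposition 8 we omit functionals that vanish by convention.

*Step 1: choosing a side.* Apply Proposition 8 to $\Psi_{1/2}+J^+_{k+\omega}+J^-_{k-\omega}$. This gives $t_0\le M^2/8$ at which $mP_{t_0}$ and its representatives are slow. By symmetry, we may assume that its predictive levels satisfy $\langle\mathbb P(s_x\le k)\rangle\ge\langle1\rangle/2$. Lemma 16(a) gives
$$\langle\mathbb E(s_x-b)_+^2\rangle\le C\theta_0\omega^2,\tag{7}$$
which is trivial if $b=1$. By Lemma 13(b),
$$\Phi^+_x(s|k)\le\Phi_x(b|k)\mathbf 1[s>k]+C\omega(s-b)_++C(s-b)_+^2 .$$
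Also $c\omega^2\le\Phi_x(b|k)\le C\omega^2$. Lemma 14(a) now gives
$$M^{-d}J_k^+(mP_t)\le\langle\Phi_x(b|k)\rangle-c\omega^2\tag{8}$$
at $t=t_0$. By the growth bound in Proposition 8, (8) persists with a smaller $c$ on $[t_0,t_0+\tau M^2]$, for a constant $\tau\in(0,1/8]$.

*Step 2: choosing a time and a level.* Let $c_1<\kappa$ be a small constant, fixed below independently of $K$ and $N$. For $1\le j\le N+1$, put $\Delta_j=2^{1-j}c_1\omega$ and $k_j=b-\Delta_j$. For small $\theta_0$, (7) and Lemma 14(a) give $J^+_{k_j}(mP_{t_0})\le C\Delta_j^2M^d$.

Apply Proposition 8, from time $t_0$, to
$$\Psi_{1/2}+J^+_k+J^+_b+\frac1N\sum_{j\le N}\Delta_j^{-2}J^+_{k_j}.$$
We obtain $t\in[t_0,t_0+\tau M^2]$ at which the corresponding sum of energies is at most $CM^{d-2}$. From now on $s_x$ refers to $mP_t$. Inequality (7) holds again.

By Lemma 13(b),
$$\Phi_x^+(s|k)\ge\Phi_x(b|k)-Cc_1\omega^2-C\omega^2\mathbf 1[s\le k_1].$$
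Combine this with (8) and Lemma 16(a). For small $c_1$ we get $\langle\mathbb P(s_x\le k_1)\rangle\ge c$.

Let $Q=\Lambda_{KM}$. The sites outside $Q$ have total weight at most $Ce^{-K/2}M^d$. Hence there are constants $c_2,p_0>0$ such that, for all large $K$, the event
$$S=\Big\{\sum_{x\in Q}W_x\mathbf 1[s_x\le k_1]\ge c_2M^d\Big\}$$
has probability at least $p_0$.

For at least half of the indices $j\le N$, the representative for $J^+_{k_j}$ has energy at most $C\Delta_j^2M^{d-2}$. The intervals $(k_j,k_{j+1})$ are disjoint, so one of these indices also satisfies
$$|Q|^{-1}\sum_{x\in Q}\mathbb P(k_j<s_x<k_{j+1})\le2/N .\tag{9}$$

*Step 3: shrinking the upper level set.* For this $j$, put $z_x=(s_x-k_j)_+/\Delta_j$. For $|v|\le3KM/N$ and small $\theta_0$, Lemma 16(b) gives
$$|Q|^{-1}\sum_{x,x+v\in Q}\mathbb E(z_x-z_{x+v})^2\le C_KN^{-2}.\tag{10}$$
Let $T_x$ be the point of $[1/6,1/3]$ nearest to $z_x$. If $z_x\notin(0,1/2)$ and $T_x\ne T_y$, then $|z_x-z_y|\ge1/6$. Thus
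$$|T_x-T_y|\le|z_x-z_y|\,\mathbf 1[0<z_x<1/2]+6(z_x-z_y)^2 .$$

Set $\Gamma(v)=|Q|^{-1}\sum_{x,x+v\in Q}\mathbb E|T_x-T_{x+v}|$. By (9), (10) and Cauchy–Schwarz, $\Gamma(v)\le C_KN^{-3/2}$ for $|v|\le3KM/N$. Any difference of two sites of $Q$ is a sum of $N$ such vectors whose coordinates agree in sign, so the intermediate sites stay in $Q$. Hence $\Gamma(v)\le C_KN^{-1/2}$ for all $v$. Summing over $v$,
$$|Q|^{-2}\sum_{x,y\in Q}\mathbb P(s_x\le k_1,\ s_y\ge k_{N+1})\le C_KN^{-1/2}.$$
On $S$, at least $c_2M^d$ sites of $Q$ have $s_x\le k_1$. Therefore
$$\langle\mathbb P(s_x\ge k_{N+1}\mid S)\rangle\le C_KN^{-1/2}+Ce^{-K/2}.\tag{11}$$

*Step 4: conditioning.* Let $\mu$ be $mP_t$ conditioned on $S$, with predictive levels $s_x^S$. Its relative entropy with respect to $mP_t$ is at most $\log(1/p_0)$. The chain rule and Lemma 13(a) give $\sum_x\mathbb E[(s_x^S-s_x)^2\mid S]\le C$. By Lemma 14(a), (7) and (11),
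$$M^{-d}J^+_{k_{N+1}}(\mu)\le C\big\langle\mathbb E[(s_x-k_{N+1})_+^2\mid S]\big\rangle+CM^{-d}\le\Delta_{N+1}^2\big(C_KN^{-1/2}+Ce^{-K/2}\big)+C\theta_0\omega^2 .$$

Define $\gamma$ by $4\gamma\omega=\Delta_{N+1}$, and put $m_1=\mu P_{M^2/4-t}$. This last evolution costs a constant factor, by Proposition 8. Since $k_{N+1}\le k+(1-4\gamma)\omega$, choosing $K$, $N$ and $\theta_0$ in that order completes the proof. ∎

### Proofs of Corollaries 11 and 12

For Corollary 11 it suffices to consider sites $x_L$ with $x_L/L\to z$. By Lemma 13(a), the convergence to $\bar\rho$ is uniform in $s$, the function $\bar\rho$ is Lipschitz, and its inverse is $1/2$-Hölder.

Fix $\varepsilon<1/2$. Theorem 4 gives $\varepsilon$-equilibrium on a macroscopic cube $Q_0$ centred at $z$, whose size does not depend on $z$ or $L$. Take any two subcubes. By Chebyshev's inequality for $\xi^\pm$, with probability at least $1-\varepsilon-o(1)$ the averages of $u$ over both are within $C\varepsilon$ of $\bar\rho(G)$.

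These averages are deterministic, so they differ by at most $C\varepsilon$. By Lebesgue differentiation, the essential oscillation of $u$ on $Q_0$ is at most $C\varepsilon$. Hence $u$ has a continuous version, and
$$\mathbb E|G-\bar\rho^{-1}(u(z))|\le C\sqrt\varepsilon+o(1).$$
Apply Corollary 5 and let $\varepsilon\to0$.

Corollary 12 follows from Theorem 4 and Corollary 5, because the mixtures of the $\nu_s$ form a weakly compact set. ∎

## Appendix B: Technical lemmata

**Lemma 13.** *Uniformly in $x$, for levels in $[0,1]$:*

*(a) $c(s-k)^2\le|\rho_x(s)-\rho_x(k)|\le C|s-k|$ and $\Phi_x(s|k)\ge c(s-k)^2$, with constants depending only on $r$.*

*(b) If $\kappa\le k\le s<1$, then $0\le\partial_s\Phi_x(s|k)\le C(s-k)$. In particular $\Phi_x^+(s|k)\le C(s-k)_+^2$ for all $s$.*

*(c) If $0<k\le s\le s'$, then $\Phi_x(s'|k)\ge\Phi_x(s|k)+\Phi_x(s'|s)$.*

*Proof.* Write $\rho_x(s)=\sin^2\phi(s)$ with $\phi\in[0,\pi/2]$. Then $\phi'(s)=\sqrt{\pi_x}/(\pi_xs^2+(1-s)^2)$ lies in $[c,C]$. We have $|\sin^2\phi-\sin^2\psi|\ge\sin^2(\phi-\psi)$. Relative entropy is at least the squared Hellinger distance $2-2\cos(\phi-\psi)$. This proves (a).

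For (b), use $\rho_x'(s)\asymp s(1-s)$ and $\log u\le u-1$ in
$$\partial_s\Phi_x(s|k)=2\rho_x'(s)\left(\log\frac sk+\log\frac{1-k}{1-s}\right).$$

In (c), the case $s=s'$ is trivial. Otherwise the difference of the two sides is $2(\rho_x(s')-\rho_x(s))\log\frac{s(1-k)}{k(1-s)}\ge0$. ∎

**Lemma 14.** *Let $0<k<1$.*

*(a) Every $m$ is dominated by a law $m'$, saturated at $k$, with $\Psi_k(m')\le\sum_xW_x\mathbb E\,\Phi_x^+(s_x|k)$.*

*(b) $J^+_{k,M}(m)$ is attained at a saturated law. It is lower semicontinuous in $m$, nonincreasing in $k$ and nondecreasing in $M$.*

*(c) If $m\ge p\,m_1$ for a law $m_1$, then $\Psi_k(m_1)\le(\Psi_k(m)+1)/p$ and $J_k^+(m_1)\le(J_k^+(m)+1)/p$.*

*Proof.* (a) Reveal $\eta$ site by site. If $s_x<k$ and $\eta_x=0$, use a fresh coin to add a particle with probability $(\rho_x(k)-\rho_x(s_x))/(1-\rho_x(s_x))$. Call the result $\zeta$. Given the earlier values of $\eta$ and the earlier coins, $\zeta_x$ has mean $\rho_x(s_x\vee k)$. Conditioning only on the earlier values of $\zeta$ keeps this mean at least $\rho_x(k)$. By convexity, it does not increase the expected entropy. Now use (1).

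(b) The functional $\Psi_k$ is weakly continuous, because $H_n\le C(k)|\Lambda_n|$. The relation $\preceq$ is closed and the space of laws is compact. This gives a minimizer and lower semicontinuity. Apply (a) to a minimizer to saturate it. Apply (a) at a higher level, with Lemma 13(c), for monotonicity in $k$. Finally, $W_x$ increases with $M$.

(c) Write $m=pm_1+(1-p)m_2$. On each $\Lambda_n$,
$$pH_n(m_1)+(1-p)H_n(m_2)\le H_n(m)+\log2 ,$$
which gives the first bound. For the second, couple $m$ monotonically with its minimizer and reweight the coupling by $dm_1/dm$. Apply the first bound to the dominating marginal. ∎

**Lemma 15.** *Suppose that $m$ is saturated at $k\in[\kappa,1)$, or that $k=1/2$ and $m$ is arbitrary. For $M\ge M_0$,*
$$D^+\Psi_k(mP_t)\big|_{t=0}\le-c\,\mathcal E(m)+CM^{-2}\Psi_k(m).$$

*Proof.* Write $\mathcal L=\sum_{\mathsf c}a_{\mathsf c}\mathcal L_{\mathsf c}$, where $\mathcal L_{\mathsf c}$ has rate $1/\pi_x$ along each edge $(x,y)$ of $\mathsf c$. Let $g$ be the density of $m$ on $\Lambda_n$ with respect to $\nu_k$. The right derivative of $H_n$ is $\sum_{\mathsf c}a_{\mathsf c}\,m(\mathcal L_{\mathsf c}\log g)$, where the value $-\infty$ is allowed.

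Fix a cycle $\mathsf c$ meeting $\Lambda_n$, and let $f$ be the density on $\Lambda_n\cup\mathsf c$. Then
$$f\le Cg.\tag{12}$$
For $k=1/2$ this is immediate. For saturated $m$, a set $S$ outside $\Lambda_n$ is empty with conditional probability at most $\prod_{y\in S}(1-\rho_y(k))$ given $\eta_{\Lambda_n}$. Hence $f\le g\prod_{y\in\mathsf c}\rho_y(\kappa)^{-1}$.

*One fibre.* Fix the configuration on $\Lambda_n\setminus\mathsf c$ and the number of particles on $\mathsf c$. The remaining states form a connected directed graph with at most $2^r$ vertices, whose arrows $i\to j$ are the jumps along $\mathsf c$. In-degrees equal out-degrees, since a ring has as many patterns $10$ as $01$. By Definition 1, $\nu_k(i)$ times the rate of $i\to j$ is the same for every arrow. In particular, $\nu_k$ is stationary. Put
$$F=\sum_{i\to j}f_i\log\frac{g_j}{g_i},\qquad E=\sum_{i\to j}\big(\sqrt{f_j}-\sqrt{f_i}\big)^2,\qquad I=\sum_i\big(\sqrt{f_i}-\sqrt{g_i}\big)^2,$$
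omitting from $F$ the terms with $f_i=0$.

If $\mathsf c\subset\Lambda_n$, then $f=g$. The inequality $\log u\le2(\sqrt u-1)$ and the balance of degrees give $F\le-E$. In general we claim
$$F\le C\big(E+\sqrt{EI}\big).\tag{13}$$
By homogeneity assume $\max_if_i=1$. Connectivity gives $|1-f_i|\le C\sqrt E$ for all $i$.

- Suppose $\min_if_i\ge1/2$. Then $g_i\ge c$ by (12), so $|\log g_i|\le C|\sqrt{g_i}-1|\le C(\sqrt I+\sqrt E)$. By the balance of degrees, $F=\sum_{i\to j}(f_i-1)\log(g_j/g_i)$, and (13) follows.
- Otherwise $E\ge c$. By (12), $f_i\log(g_j/g_i)\le2f_i\sqrt{g_j/g_i}\le C\sqrt{g_j}\le C(1+\sqrt I)$, and (13) follows again.

*Summation.* Put $e_n(\mathsf c)=\sum_{(x,y)\in\mathsf c}\sigma_{\Lambda_n}(x,y)^2$ and $I_n(\mathsf c)=\int f\log(f/g)\,d\nu_k$. Let $\partial_n$ be the set of cycles that meet both $\Lambda_n$ and its complement. Sum over fibres, and bound squared Hellinger distance by entropy. This gives
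$$D^+H_n\le-\frac1r\sum_{\mathsf c\subset\Lambda_n}e_n(\mathsf c)+C\sum_{\mathsf c\in\partial_n}\left(e_{n+r}(\mathsf c)+\sqrt{e_{n+r}(\mathsf c)I_n(\mathsf c)}\right).\tag{14}$$

The cycles split into boundedly many families of disjoint cycles. Conditional relative entropy with respect to a product measure is superadditive. Hence $\sum_{\mathsf c\in\partial_n}I_n(\mathsf c)\le C(H_{n+r}-H_n)$, and
$$\sum_nw_n\sum_{\mathsf c\in\partial_n}I_n(\mathsf c)\le C(e^{r/M}-1)\Psi_k\le C\Psi_k/M .$$

Let $\Sigma=\sum_nw_n\sum_{\mathsf c\subset\Lambda_n}e_n(\mathsf c)$. Each cycle lies in $\partial_n$ for at most $r$ values of $n$. Also $e_n$ increases with $n$, and $\sum_{n'\ge n+r}w_{n'}\ge cMw_n$. Thus
$$\sum_nw_n\sum_{\mathsf c\in\partial_n}e_{n+r}(\mathsf c)\le C\Sigma/M .$$
Summing (14) with weights $w_n$ therefore gives
$$D^+\Psi_k\le-\Sigma/r+C\Sigma/M+C\sqrt{\Sigma\Psi_k}/M\le-c\Sigma+CM^{-2}\Psi_k .$$

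To justify the interchange of derivative and sum, note that (12) holds for every law with a constant depending on $k$. So (13) bounds all difference quotients of $H_n$ above by $C(k)n^{d-1}$, and the reverse Fatou lemma applies. Finally, $\mathcal E\le C\Sigma$ by Proposition 6(a) and condition 3 of Definition 1. ∎

For the last two lemmas, identify a box that does not wrap around the torus with a box of $\mathbb Z^d$. Apply Proposition 6(a) along the translates of one monotone lattice path from $0$ to $v$. With Cauchy–Schwarz this gives
$$\sum_{x,x+v\in\Lambda_n}\sigma_{\Lambda_n}(x,x+v)^2\le C|v|^2D_n .\tag{15}$$

**Lemma 16.** *Let $\max(R,M_0)\le M\le L/8$, and call a law slow if its energy is at most $M^{d-3/2}$. Let $\kappa\le k<1$. Suppose that $m$ and its representative $m'$ for $J_k^+$ are both slow. Then the predictive levels of $m$ satisfy the following.*

*(a) $\langle\mathbb E\,\Phi^+_x(s_x|k)\rangle\le M^{-d}J_k^+(m)+CM^{-\beta}$.*

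*(b) If $K\ge1$, $(K+2)M\le L/2$ and $Q=\Lambda_{KM}$, then for every $v$,*
$$M^{-d}\sum_{x,x+v\in Q}\mathbb E(s_x\vee k-s_{x+v}\vee k)^2\le C_K\left(|v|^2M^{-d}\mathcal E(m')+M^{-\beta}\right).$$

*Proof.* Let $n=\lfloor M^{1/(d+1)}\rfloor$. If $n<|x|<L/2-n-1$, then within distance $n$ of $x$ there are $n$ sites of smaller norm and $n$ sites of larger norm. Fix such sets $B(x)$ and $B'(x)$, and put $\hat s_x=\hat s_{B(x)}$. The remaining sites have total weight at most $CnM^{d-1}$; for these put $\hat s_x=0$.

For $x\in\Lambda_j$, let $\bar\sigma_j(x)$ be the largest value of $\sigma_{\Lambda_{j+n}}$ on pairs within distance $n$ of $x$. By Proposition 6(a), $\sum_{x\in\Lambda_j}\bar\sigma_j(x)^2\le Cn^{d+1}D_{j+n}$. For a slow law it follows that
$$M^{-d}\sum_jw_j\sum_{x\in\Lambda_j}\bar\sigma_j(x)^2\le CM^{-1/2}.$$
Proposition 6(c) and Cauchy–Schwarz now give
$$\langle\mathbb E(s_x-\hat s_x)^2\rangle\le C(M^{-1/4}+n^{-1/4})\le CM^{-2\beta}.\tag{16}$$

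Couple $\eta\sim m$ below $\zeta\sim m'$. Let $s'_x$ be the predictive levels of $\zeta$, and put $u_x=s_x\vee k$. We have $\hat s_x(\eta)\le\hat s_x(\zeta)$ and $s'_x\ge k$. Applying (16) to both laws gives
$$\langle\mathbb E(u_x-s_x')_+\rangle\le CM^{-\beta}.$$
Lemma 13 gives the pointwise inequality
$$c(s_x'-u_x)^2+\Phi_x(u_x|k)\le\Phi_x(s_x'|k)+C(u_x-s'_x)_+ .$$
Averaging proves (a), since $\langle\mathbb E\,\Phi_x(s'_x|k)\rangle=M^{-d}J_k^+(m)$. By Lemma 14(a), this last quantity is at most $\langle\mathbb E\,\Phi_x(u_x|k)\rangle$. Hence we also obtain
$$\langle\mathbb E(s_x'-u_x)^2\rangle\le CM^{-\beta}.\tag{17}$$

Since $W_x\ge e^{-K}$ on $Q$, (16) and (17) reduce (b) to the same estimate for $\hat s_x(\zeta)$. Compute swap costs for $m'$ in $A=\Lambda_{(K+1)M}$, and let $\bar\sigma(x)$ be the largest cost within distance $n$ of $x$. By Proposition 6(a,b), outside the exceptional sites,
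$$\mathbb E\big(\hat s_x(\zeta)-\hat s_{x+v}(\zeta)\big)^2\le C\left(\sigma_A(x,x+v)^2+\bar\sigma(x)^2+\bar\sigma(x+v)^2+n^{-1/2}\right).$$
Sum over $x$. The squared nearest-neighbour costs in $A$ sum to at most $C_K\mathcal E(m')$. So (15) bounds the first term, and the other terms contribute at most $C_KM^{d-\beta}$. ∎

**Lemma 17.** *There is a constant $\lambda_0\in(0,1/16]$ with the following property. Let $0<\lambda\le\lambda_0$, $k\ge\kappa$, $0<\varepsilon\le1$ and $t\in[\lambda^2M^2,M^2]$. Assume*
$$\lambda^{7d}M\ge M_0,\qquad R+M\le L/4,\qquad\varepsilon^4\lambda^{25d^2}M^{2d}\ge(R+M)^d .$$
*If $J^+_{k,M}(m)\le h$, there is a law $\tilde m$ with*
$$d_{\rm TV}(mP_t,\tilde m)\le\frac{C(h+1)}{\varepsilon^2\lambda^{7d^2}M^d},\qquad J^+_{k+\varepsilon,\lambda M}(\tilde m)\le\lambda^{10d}(h+1).$$

*Proof.* We may assume $k':=k+\varepsilon<1$. Proposition 8 gives $t'\in[t-\lambda^2M^2,t]$ and $\mu\succeq mP_{t'}$ with
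$$\Psi_{k,M}(\mu)\le Ch,\qquad\mathcal E_M(\mu)\le Ch/(\lambda M)^2 .$$
Put $A=\Lambda_{R+M}$ and $\ell=\lceil\lambda^{7d}M\rceil$, and tile $\mathbb Z^d$ by cubes of side $\ell$. The assumptions imply
$$\varepsilon^4\ell^{2d}\ge\lambda^{-11d}(R+M)^d .\tag{18}$$

*Discarding dense cubes.* Put $k''=k+\varepsilon/2$. Let $E$ be the event that some cube $B\subset A$ of the tiling has $U_B>\nu_{k''}(U_B)$ or $V_B<\nu_{k''}(V_B)$.

Under $\nu_k$, either inequality is a deviation of at least $c\varepsilon(1-k)$ from the mean. The summands are bounded and have variance at most $C(1-k)^2$. Since $\varepsilon\le1-k$, Bernstein's inequality bounds each probability by $e^{-c\varepsilon^2\ell^d}$. By (18), a union bound gives $\nu_k(E)\le e^{-c\varepsilon^2\ell^d}$ with a smaller $c$.

The relative entropy of $\mu$ on $A$ is at most $Ch$. The entropy inequality therefore gives
$$\mu(E)\le\frac{Ch+\log2}{\log(1/\nu_k(E))}\le\frac{C(h+1)}{\varepsilon^2\ell^d}.$$
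We may assume this is at most $1/2$. Otherwise the lemma holds with $\tilde m=\nu_0$ after doubling $C$.

By Lemma 13(a), the means of $U_B$ under $\nu_{k''}$ and $\nu_{k'}$ differ by at least $c_3\varepsilon^2$, and so do those of $V_B$. Define
$$\chi=\min_{B\subset A}\min\left\{1,\ \frac{(\nu_{k'}(U_B)-U_B)_+}{c_3\varepsilon^2},\ \frac{(V_B-\nu_{k'}(V_B))_+}{c_3\varepsilon^2}\right\}.$$
Then $\chi=1$ outside $E$, and a swap changes $\chi$ by at most $C\varepsilon^{-2}\ell^{-d}$.

Let $\mu'=\chi^2\mu/\mu(\chi^2)$. By the triangle inequality in $\ell^2$, its swap costs $\sigma'$ and those of $\mu$ satisfy
$$\sigma_A'(x,y)\le C\sigma_A(x,y)+C\varepsilon^{-2}\ell^{-d}.$$
Lemma 14(c) gives $\Psi_{k,M}(\mu')\le C(h+1)$. Reweighting a monotone coupling of $mP_{t'}$ and $\mu$ by $\chi^2$ gives a law $m'\preceq\mu'$ with $d_{\rm TV}(mP_{t'},m')\le\mu(E)$.

*Bounding the predictive levels.* Let $s_x$ refer to $\mu'$. For $|x|\le R+M/2$, take the cube adjacent to the one containing $x$, in the outward direction of a largest coordinate of $x$. This cube lies in $A$, within distance $2\ell$ of $x$, and all its sites come after $x$.

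By the definition of $\chi$, Proposition 6(d) applies to this cube at level $k'$. With (15) and (18), we get
$$\sum_{|x|\le R+M/2}\mathbb E(s_x-k')_+^2\le C\ell^2\mathcal E_M(\mu)+C(R+M)^d\varepsilon^{-4}\ell^{-2d}\le C\lambda^{11d}(h+1).$$

For $|x|>R+M/2$, the weight $W_x$ at scale $\lambda M$ is at most $e^{-1/(4\lambda)}$ times its value at scale $M$. Also $\Phi_x^+(s|k')\le\Phi_x(s|k)$. Lemma 14(a) and Lemma 13(b) now give
$$J^+_{k',\lambda M}(m')\le C\big(\lambda^{11d}+e^{-1/(4\lambda)}\big)(h+1).$$

Put $\tilde m=m'P_{t-t'}$. By Proposition 8 at scale $\lambda M$, this costs another constant factor. The lemma follows if $\lambda_0$ is small enough. ∎
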